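\documentclass[12pt,journal,onecolumn,draftclsnofoot]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Div}{\mathcal D}
\newcommand{\F}{\mathbb F_q}
\title{Cyclic Codes with Cyclotomic Spectra Achieve Capacity \mbox{over Every Finite Field}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $n$ be coprime to a prime power $q$. A set of divisors of $n$ determines a cyclic code over $\F$
whose check polynomial is a product of cyclotomic polynomials. We prove that all these codes achieve
Shannon capacity under symbolwise decoding as the least prime factor $P$ of $n$ tends to infinity.
More precisely, on every symmetric channel the equivocation per symbol exceeds the least value permitted
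by the rate by $O((\ln P)^{-1/2})$, with a constant depending only on the characteristic. The condition
on $P$ cannot be dropped. For every rate we give explicit lengths at which the code with check
polynomial $\Phi_n$, an iterated product of single parity checks, can be decoded in $O(n\ln n)$
operations. Its block error probability tends to zero on every symmetric channel of larger capacity,
over every finite field. A product with a BCH code gives capacity-achieving cyclic codes with
quasi-linear decoding and block error probability $\exp(-n/(\ln n)^{1+o(1)})$. We also obtain
distance-preserving extensions that asymptotically attain the sphere-covering bound. The proof adjoins
one prime to the length at a time. It combines the polynomial Freiman--Ruzsa theorem with a convex
estimate maintained for all spectra at once.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $n$ be coprime to a prime power $q$, and let $S$ be a set of divisors of $n$. The product of the
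cyclotomic polynomials $\Phi_d$, $d\in S$, is the check polynomial of a cyclic code $D_S$ of length $n$
over $\F$. We call $D_S$ a \emph{cyclotomic code} and $S$ its \emph{spectrum}. These are the cyclic codes
fixed by every multiplier, and one spectrum defines a code over each field of characteristic prime to $n$.
Zhu and Wu~\cite{zw} study the largest dimension that can be reached from $S=\{n\}$ without lowering the
minimum distance $2^k$, where $k$ is the number of distinct prime divisors of $n$. Their optimal spectra
encode covering designs, and the optimal dimension can change with the characteristic. Since
$2^k=n^{o(1)}$, this distance guarantees the correction of very few errors. One may ask instead that the
code correct a fixed proportion of random errors. How large can its dimension then be, and how does the
answer depend on the spectrum and on the characteristic?

For squarefree $n$ the code with spectrum $\{n\}$ is a product of single-parity-check codes. Iterated
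products go back to Elias~\cite{elias}, who obtained vanishing error probability at positive rates
below capacity. The weight distribution of parity-check products is studied in~\cite{ctb}, and their
successive cancellation decoding in~\cite{cos}. On erasure channels, Kudekar et al.~\cite{kud} showed
that doubly transitive codes achieve capacity, and Kumar, Calderbank, and Pfister~\cite{kcp} extended
this to cyclic codes with less symmetry. Natarajan and Krishnan~\cite{nk} applied the latter result to
Berman codes, which are close relatives of the codes $D_S$. They point out that Berman codes lack the
double transitivity used by Reeves and Pfister~\cite{rp} to treat Reed--Muller codes on general binary
symmetric channels. Abbe and Sandon~\cite{as} proved the corresponding statement for the block error of
Reed--Muller codes. Punctured Reed--Muller codes are cyclic, but these theorems concern optimal decoding
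and do not provide an efficient decoder. The cyclic polar codes of~\cite{cpolar} have a fast decoder on
erasure channels, over a field that grows with the length.

In this paper we answer the question above for lengths without small prime factors. Let $X$ be a uniform
word of $D_S$, and let $Y$ be the output of a symmetric channel of capacity $\kappa$, as defined in
Section~\ref{sec:prelim}. Entropies are taken to base $q$. If $D_S$ has rate $R$, then
Theorem~\ref{main} gives
\[
 0\le \frac{H(X\mid Y)}{n}-\max\{0,R-\kappa\}
   \le K_0\Bigl(\sum_{p\mid n}\frac1{p\ln p}\Bigr)^{1/2},
\]
where $K_0$ depends only on the characteristic. The right side is $O((\ln P)^{-1/2})$, where $P$ is the
least prime factor of $n$. Thus, as $P\to\infty$, the decoding threshold is the Shannon limit for every
spectrum and in every characteristic. This applies in particular to all the optimal codes of~\cite{zw}
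at such lengths.

For example, let $n$ be the product of the primes between $P$ and $P^2$. The codes generated by $\Phi_n$
and by $(X^n-1)/\Phi_n$ both have rate tending to $1/2$. The first contains a word of weight at most
$2P$, whereas the second has minimum distance $2^k$. Nevertheless both have vanishing symbol error
probability on every symmetric channel of capacity greater than $1/2$. By contrast, if a fixed prime $p$
divides $n$, the code generated by $X^{n/p}-1$ consists of $n/p$ unrelated parity checks. Its performance
does not improve with $n$.

Two consequences concern explicit sequences of lengths. For each $R\in(0,1)$, Theorem~\ref{dec:main}
gives lengths at which the code with spectrum $\{n\}$ has rate tending to $R$ and a block decoder using
$O(n\ln n)$ operations. The same lengths serve for every field and every symmetric channel of capacity
greater than $R$. Corollary~\ref{dec:bch} improves the block error probability to
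$\exp(-n/(\ln n)^{1+o(1)})$ within the class of all cyclic codes. Corollary~\ref{cov:ext} gives a
distance-preserving extension, in the sense of~\cite{zw}, whose covering radius asymptotically meets
the sphere-covering bound.

The use of the polynomial Freiman--Ruzsa theorem~\cite{ggmt1,ggmt2} together with invariant subspaces to
force polarization is due to Abbe, Sandon, Shashkov, and Viazovska~\cite{assv}, for Reed--Muller codes.
The two entropy recursions of Section~\ref{sec:inv} are iterates of Ar\i kan's transforms~\cite{arikan}.
Reed--Muller codes form a chain, whereas the two sections of an arbitrary spectrum need not be nested.
The new step is an induction over all spectra simultaneously, in which a strictly convex bound absorbs
the loss caused by these incomparable sections. The passage from symbol error to block error follows
Elias~\cite{elias} and Forney~\cite{forney}, and could equally start from other cyclic codes with small
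symbol error. See~\cite{pr,zhang} for recent uses of that idea. Our convergence rates are slow, and we
do not obtain linear minimum distance. Whether cyclic codes over a fixed field are asymptotically good
is not settled here.

Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:inv} associates a subcode and a supercode
with each cyclotomic code, and Section~\ref{sec:main} uses them to prove the main bound.
Sections~\ref{sec:dec} and~\ref{sec:cov} treat decoding and covering, respectively.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cyclotomic codes and product coordinates}
All lengths are coprime to $q$, and the length one is allowed. Write $\Div(n)$ for the set of positive
divisors of $n$. For $d\mid n$ and $S\subseteq\Div(n)$ put
\[
 V_d^{(n)}=\bigl\langle (X^n-1)/\Phi_d(X)\bigr\rangle,\qquad
 D_S=\bigoplus_{d\in S}V_d^{(n)} .
\]
The component $V_d^{(n)}$ has dimension $\varphi(d)$. We write $R(C)$ for the rate of a linear code $C$.
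For coprime $m$ and $r$, the Chinese remainder theorem identifies $\F^{mr}$ with
$\F^m\otimes\F^r$ and $V_{uv}^{(mr)}$ with $V_u^{(m)}\otimes V_v^{(r)}$, where $u\mid m$ and $v\mid r$.
A word of length $mr$ then consists of $r$ \emph{slices} of length $m$. At a prime length $p$,
the components $V_1^{(p)}$ and $V_p^{(p)}$ are the repetition code and the zero-sum code.

Suppose that $n$ is squarefree. Its positions form the grid $\prod_{p\mid n}\mathbb Z/p\mathbb Z$.
A \emph{line in direction $p$} is obtained by fixing all other coordinates. The component $V_d^{(n)}$
consists of the words that sum to zero on each line in a direction $p\mid d$ and are constant on each
line in the remaining directions. In particular $V_n^{(n)}$ has minimum distance $2^k$, where $k$ is the
number of directions. Let $\Gamma_n$ be the group of linear maps generated by all permutations of each
coordinate set $\mathbb Z/p\mathbb Z$ and, if $q$ is not prime, by the nonzero scalars.

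\begin{lemma}\label{pre:inv}
For squarefree $n$, the additive subgroups of $\F^n$ invariant under $\Gamma_n$ are exactly the
cyclotomic codes.
\end{lemma}

\begin{proof}
The description above shows that each $V_d^{(n)}$ is invariant. Conversely, an invariant subgroup $C$ is
an $\F$-subspace. It is preserved by averaging along any direction, so it is the direct sum of its
intersections with the components. Let $0\ne w\in C\cap V_d^{(n)}$ and let $p\mid d$ be prime. Since $p$
is invertible, $w$ has two different slices $w_a,w_b$ in direction $p$. Subtracting from $w$ its image
under the transposition of $a$ and $b$ gives $(e_a-e_b)\otimes(w_a-w_b)\in C$, where $e_a,e_b$ are unit
vectors. Repeating this for every prime divisor of $d$ gives a nonzero multiple of a tensor product of
two-point differences and constant words. Its images under $\Gamma_n$ span $V_d^{(n)}$.
\end{proof}

\subsection{Symmetric channels and equivocation}
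By a \emph{symmetric channel} we mean a memoryless channel that sends $x\in\F$ to $(x+Z,\Theta)$, where
the pair $(Z,\Theta)$ takes finitely many values and is independent of $x$. If $q$ is not prime, we also
require $(aZ,\Theta)$ to have the law of $(Z,\Theta)$ for every $a\in\F^\times$. This includes the $q$-ary
symmetric and erasure channels and, up to equivalence, every binary-input symmetric channel with
finitely many outputs. Some condition is needed when $q$ is not prime, since noise that is uniform on
the prime field defeats every nonzero code defined over that field. The capacity is
$\kappa=1-H(Z\mid\Theta)$. Throughout, entropies are to base $q$ and $x_+=\max\{0,x\}$.

From now on $Z$ and $\Theta$ denote vectors of independent copies of these variables, of whatever length
is under discussion. We write $Z\bmod C$ for the coset of $Z$ modulo a subgroup $C$. The
\emph{equivocation} of a linear code $C$ is
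\[
                         E(C)=H(Z\mid Z\bmod C,\ \Theta).
\]
It equals $H(X\mid Y)$ when a uniform word $X\in C$ is sent and $Y$ is received, because the posterior law
of the noise is its prior law restricted to one coset of $C$. For $C\subseteq C'$ the chain rule gives
\begin{equation}\label{eq:mono}
 E(C')-E(C)=H(Z\bmod C\mid Z\bmod C',\ \Theta)\in[0,\ \dim C'-\dim C].
\end{equation}
Taking $C'=\F^n$, for which $E(C')=n(1-\kappa)$, we obtain
\begin{equation}\label{eq:lower}
                         E(C)/n\ge (R(C)-\kappa)_+ .
\end{equation}

\section{Invariant subspaces and independent copies of the noise}\label{sec:inv}

Adjoining a prime $p$ to the length produces $p$ independent slices of noise. A check in the new
direction reveals their sum, while a word constant in that direction leaves only their differences
unchanged. The following result describes both situations in terms of cyclotomic codes of the old length.

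\begin{proposition}\label{inv:two}
There is a constant $K$, depending only on the characteristic, with the following property.
Let $C$ be a cyclotomic code of squarefree length $m$. Let $Z_1,\ldots,Z_p$ be independent noise vectors
of length $m$, where $p\ge2$, and let $\Theta$ collect their side information. Put
$\eta=K/\lfloor\log_2p\rfloor$. There are cyclotomic codes $U\subseteq C\subseteq L$ such that
\begin{align}
 E(C)&\le E(U)+\eta m, \label{eq:U1}\\
 H\bigl(Z_1+\cdots+Z_p\mid (Z_i\bmod C)_{i\le p},\ \Theta\bigr)&\ge\dim U-\eta m, \label{eq:U2}\\
 E(C)&\le E(L)-\dim(L/C)+\eta m, \label{eq:L1}\\
 H\bigl(Z_1\bmod C\mid (Z_i-Z_1\bmod C)_{i\le p},\ \Theta\bigr)&\le\dim(L/C)+\eta m. \label{eq:L2}
\end{align}
\end{proposition}

For random variables $A,B$ in a finite abelian group, the Ruzsa distance is
\[
 d[A;B]=H(A'-B')-\tfrac12H(A)-\tfrac12H(B),
\]
where $A',B'$ are independent copies. It is nonnegative and symmetric and satisfies the triangle
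inequality. We use the entropic polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners, and
Tao~\cite[Th.~1.3]{ggmt2}: if the group has exponent dividing $\ell$, there is a subgroup $U$ whose uniform
distribution $\nu_U$ satisfies
\begin{equation}\label{eq:pfr}
               d[A;\nu_U],\ d[B;\nu_U]\le c\,\ell^3\,d[A;B],
\end{equation}
where $c$ is an absolute constant. We need a conditional form in which $U$ inherits the symmetries of
the problem. A statement of this kind is obtained in~\cite{assv} through an orbit localization lemma.
Here submodularity gives a short proof. For an additive subgroup $U$ we write $\dim U=\log_q|U|$.

\begin{lemma}\label{inv:pfr}
Let a group $\Gamma$ act linearly on a finite vector space $G$ over $\F$. Let $X\in G$ and $Y$ be random
variables taking finitely many values. Suppose that $H(X\bmod\gamma U\mid Y)=H(X\bmod U\mid Y)$ for all
$\gamma\in\Gamma$ and all subgroups $U$. Let $(X',Y')$ be an independent copy of $(X,Y)$ and put, with
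either sign,
\[
                    \delta=H(X\pm X'\mid Y,Y')-H(X\mid Y).
\]
Then there is a $\Gamma$-invariant subgroup $U$ with
\[
 H(X\bmod U\mid Y)\le K\delta,\qquad H(X\mid X\bmod U,\ Y)\ge\dim U-K\delta,
\]
where $K$ depends only on the characteristic.
\end{lemma}

\begin{proof}
Let $X_y$ have the law of $X$ given $Y=y$. For a subgroup $U$ put
\[
 f(U)=\mathbb E_y\,d[X_y;\nu_U]=H(X\bmod U\mid Y)+\tfrac12\dim U-\tfrac12H(X\mid Y).
\]
Since $\delta=\mathbb E_{y,y'}\,d[X_y;\mp X_{y'}]$, we can fix $y'$ so that $B=\mp X_{y'}$ satisfies
$\mathbb E_y\,d[X_y;B]\le\delta$. Then $d[X_y;B]\le\delta$ for some $y$. By~\eqref{eq:pfr} there is a
subgroup $U_0$ with $d[B;\nu_{U_0}]\le c\ell^3\delta$, where $\ell$ is the characteristic. The triangle
inequality gives $f(U_0)\le(c\ell^3+1)\delta$.

The cosets of $X$ modulo $U_1$ and $U_2$ together determine its coset modulo $U_1\cap U_2$, and each
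determines its coset modulo $U_1+U_2$. Submodularity of entropy therefore gives
\[
                 f(U_1+U_2)+f(U_1\cap U_2)\le f(U_1)+f(U_2).
\]
Hence the sum of two minimizers of $f$ is a minimizer, and there is a unique largest minimizer $U$.
It is invariant because $f$ is invariant. Finally, by the chain rule,
\[
 2f(U)=H(X\bmod U\mid Y)+\bigl(\dim U-H(X\mid X\bmod U,\ Y)\bigr).
\]
Both summands are nonnegative, so we may take $K=2(c\ell^3+1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{inv:two}]
Put $J=\lfloor\log_2p\rfloor$, and let $\Theta_i$ be the side information of $Z_i$. Each element of
$\Gamma_m$ preserves $C$ and preserves the law of $(Z_i,\Theta_i)$, if the coordinates of $\Theta_i$ are
permuted accordingly. The invariance hypothesis of Lemma~\ref{inv:pfr} therefore holds in both
applications below.

\emph{The subcode.}
For $0\le j\le J$ let
\[
 X_j=Z_1+\cdots+Z_{2^j},\qquad Y_j=(Z_i\bmod C,\ \Theta_i)_{i\le2^j}.
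\]
The numbers $H(X_j\mid Y_j)$ lie in $[0,m]$. Their consecutive differences are the values of $\delta$,
with the plus sign, for the pairs $(X_j,Y_j)$. Thus $\delta\le m/J$ for some $j<J$.
Lemmas~\ref{inv:pfr} and~\ref{pre:inv} give a cyclotomic code $U$ with
\[
 H(X_j\bmod U\mid Y_j)\le\eta m,\qquad H(X_j\mid X_j\bmod U,\ Y_j)\ge\dim U-\eta m .
\]
Since $Y_j$ determines $X_j\bmod C$, replacing $U$ by $U\cap C$ changes neither entropy. We may therefore
assume $U\subseteq C$. The $Z_i$ remain independent given their cosets and side information, and adding
an independent summand cannot decrease entropy. Together with~\eqref{eq:mono}, this gives
\[
 E(C)-E(U)=H(Z_1\bmod U\mid Z_1\bmod C,\ \Theta_1)\le H(X_j\bmod U\mid Y_j)\le\eta m .
\]
For the same reason the left side of~\eqref{eq:U2} is at least $H(X_j\mid Y_j)\ge\dim U-\eta m$.

\emph{The supercode.}
Now work in $G=\F^m/C$. Let $X=Z_1\bmod C$ and $Y_j=(Z_i-Z_1\bmod C,\ \Theta_i)_{i\le2^j}$.
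The indices $2^j<i\le2^{j+1}$ supply an independent copy $(X',Y_j')$ of $(X,Y_j)$, and $Y_{j+1}$ is
equivalent to $(Y_j,Y_j',X-X')$. By the chain rule,
\[
 H(X\mid Y_{j+1})=2H(X\mid Y_j)-H(X-X'\mid Y_j,Y_j')=H(X\mid Y_j)-\delta,
\]
where $\delta$ is now taken with the minus sign. Again $\delta\le m/J$ for some $j<J$. The two lemmas
give a cyclotomic code $L\supseteq C$ with
\[
 H(X\bmod L\mid Y_j)\le\eta m,\qquad H(X\mid X\bmod L,\ Y_j)\ge\dim(L/C)-\eta m .
\]
The first inequality gives $H(X\mid Y_j)\le\dim(L/C)+\eta m$, and further conditioning
yields~\eqref{eq:L2}. Since $Y_j$ includes $\Theta_1$, the second gives
\[
 E(L)-E(C)=H(X\mid X\bmod L,\ \Theta_1)\ge\dim(L/C)-\eta m ,
\]
which is~\eqref{eq:L1}.
\end{proof}

\section{The equivocation of an arbitrary cyclotomic spectrum}\label{sec:main}

Put
\[
                     \sigma(n)=\sum_{p\mid n}\frac1{p\ln p},
\]
the sum being over primes. If $P$ is the least prime factor of $n$, Chebyshev's estimate and partial
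summation give $\sigma(n)=O(1/\ln P)$~\cite[Sec.~2.2]{mv}. The following theorem shows that the
bound~\eqref{eq:lower} is then nearly attained by every spectrum.

\begin{theorem}\label{main}
Let $K_0=3K+4$, with $K$ as in Proposition~\ref{inv:two}. For every $n$ coprime to $q$, every
$S\subseteq\Div(n)$, and every symmetric channel of capacity $\kappa$,
\[
            0\le \frac{E(D_S)}{n}-\bigl(R(D_S)-\kappa\bigr)_+\le K_0\sqrt{\sigma(n)} .
\]
\end{theorem}

\subsection{Adjoining one prime to the length}
Let $pm$ be squarefree, with $p$ prime. Every cyclotomic code of length $pm$ has the form
\begin{equation}\label{eq:sections}
                    D=C\otimes V_p^{(p)}+C'\otimes V_1^{(p)},
\end{equation}
where $C$ and $C'$ are cyclotomic codes of length $m$. Let $U$, $L$ and $\eta$ be given by
Proposition~\ref{inv:two} for $C$ and $p$. Define four numbers in $[0,1]$ by
\[
 \begin{aligned}
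 a&=R(C)-R(C\cap C'),&\qquad \alpha&=R(C)-R(U),\\
 b&=R(C+C')-R(C),&\qquad \beta&=R(L)-R(C).
 \end{aligned}
\]
Thus $D$ is obtained from $p$ unrelated copies of $C$ by imposing $am$ checks and adjoining $bm$
generators. In particular $R(D)=R(C)+(b-a)/p$.

\begin{lemma}\label{main:step}
With this notation,
\[
       \frac{E(D)}{pm}\le\frac{E(C)}{m}+\frac{\min\{b,\beta\}-(a-\alpha)_++2\eta}{p}.
\]
\end{lemma}

\begin{proof}
Let $D_0=C\otimes V_p^{(p)}+(C\cap C')\otimes V_1^{(p)}$. Since $p$ is invertible, $D_0$ consists of the
words whose $p$ slices lie in $C$ and have sum in $C\cap C'$. Comparing $D_0$ with $C^p$
by~\eqref{eq:mono} gives
\[
 E(D_0)=pE(C)-H\bigl(Z_1+\cdots+Z_p\bmod (C\cap C')\mid(Z_i\bmod C)_{i\le p},\ \Theta\bigr).
\]
The entropy on the right is nonnegative. By~\eqref{eq:U2} it is also at least
$\dim U-\dim(C\cap C')-\eta m=(a-\alpha-\eta)m$. Hence
\[
                 E(D_0)\le pE(C)-(a-\alpha)_+m+\eta m .
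\]
Next, $E(D)-E(D_0)\le\dim D-\dim D_0=bm$. For a second bound, observe that any two slices of a word of
$D$ differ by a word of $C$. Thus $Z\bmod D$ determines all the cosets $Z_i-Z_1\bmod C$. Moreover, a word
of $D$ whose first slice lies in $C$ belongs to $D_0$. Therefore $Z\bmod D$ and $Z_1\bmod C$ together
determine $Z\bmod D_0$. By~\eqref{eq:mono} and~\eqref{eq:L2},
\[
 E(D)-E(D_0)\le H\bigl(Z_1\bmod C\mid(Z_i-Z_1\bmod C)_{i\le p},\ \Theta\bigr)\le(\beta+\eta)m .
\]
Adding the bounds and dividing by $pm$ proves the lemma.
\end{proof}

\subsection{Induction over all spectra}
The numbers $\alpha$ and $\beta$ measure the possible loss in Lemma~\ref{main:step}. If $\alpha$ is large,
however, \eqref{eq:U1} says that a much smaller code has nearly the equivocation of $C$. If $\beta$ is
large, \eqref{eq:L1} gives a similar comparison with a much larger code. An induction hypothesis for
all spectra then gives an improved bound for $C$ itself. We make this improvement pay for the loss by
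replacing $x_+$ with a strictly convex function.

\begin{proof}[Proof of Theorem~\ref{main}]
The lower bound is~\eqref{eq:lower}. At length one the two codes have equivocations $0$ and $1-\kappa$,
so equality holds there. Assume $n>1$ and put $\varepsilon=4\sqrt{\sigma(n)}$. The upper bound is trivial
if $\varepsilon>1$, so assume $\varepsilon\le1$. For each prime $p\mid n$ we have $\sigma(n)\ge p^{-2}$, and
hence $\varepsilon p\ge4$. Define
\[
              \psi(x)=\varepsilon\ln\bigl(1+e^{x/\varepsilon}\bigr).
\]
This function is convex and satisfies $x_+\le\psi(x)\le x_++\varepsilon\ln2$.

Fix $x$ and put $s=\psi'(x)=1/(1+e^{-x/\varepsilon})\in(0,1)$. For $u\ge0$ one has
$\psi'(x-u)\ge e^{-u/\varepsilon}s$ and $1-\psi'(x+u)\ge e^{-u/\varepsilon}(1-s)$. For $0\le v\le1$,
concavity in $v$ gives $\int_0^ve^{-u/\varepsilon}\,du\ge\varepsilon(1-e^{-1/\varepsilon})v\ge\varepsilon v/2$.
Consequently, for $\alpha,\beta\in[0,1]$,
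\begin{equation}\label{eq:slack}
 \psi(x-\alpha)\le\psi(x)-\tfrac12\varepsilon s\alpha,\qquad
 \psi(x+\beta)-\beta\le\psi(x)-\tfrac12\varepsilon(1-s)\beta .
\end{equation}

\emph{Squarefree lengths.}
Write $\eta_p=K/\lfloor\log_2p\rfloor$. We claim that for every squarefree $m\mid n$ and every
cyclotomic code $C$ of length $m$,
\begin{equation}\label{eq:claim}
 \frac{E(C)}m\le\psi\bigl(R(C)-\kappa\bigr)+\tau(m),\qquad
 \tau(m)=\frac6\varepsilon\sum_{p\mid m}\frac{\eta_p}{p}.
\end{equation}
This holds for $m=1$. Assume it for $m$, and let $D$ be as in~\eqref{eq:sections}, with $pm$ a squarefree
divisor of $n$. Put $x=R(C)-\kappa$ and $\eta=\eta_p$. Apply the hypothesis to $C$, $U$ and $L$.
By~\eqref{eq:U1}, \eqref{eq:L1} and~\eqref{eq:slack}, the number $E(C)/m-\tau(m)$ is at most each of
\[
 \psi(x),\qquad \psi(x)-\tfrac12\varepsilon s\alpha+\eta,\qquad
 \psi(x)-\tfrac12\varepsilon(1-s)\beta+\eta .
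\]
Average these bounds with weights $1-2\theta,\theta,\theta$, where $\theta=2/(\varepsilon p)\le1/2$.
This gives
\begin{equation}\label{eq:improved}
 \frac{E(C)}m\le\psi(x)+\tau(m)-\frac{s\alpha+(1-s)\beta}{p}+\frac{4\eta}{\varepsilon p}.
\end{equation}
On the other hand, $\min\{b,\beta\}\le sb+(1-s)\beta$ and $(a-\alpha)_+\ge s(a-\alpha)$.
Lemma~\ref{main:step} therefore gives
\[
 \frac{E(D)}{pm}\le\frac{E(C)}m+\frac{s(b-a)}p+\frac{s\alpha+(1-s)\beta}{p}+\frac{2\eta}p .
\]
On substituting~\eqref{eq:improved}, the terms in $\alpha$ and $\beta$ cancel. By convexity,
\[
 \frac{E(D)}{pm}\le\psi(x)+\frac{s(b-a)}p+\tau(m)+\frac{6\eta}{\varepsilon p}
 \le\psi\Bigl(x+\frac{b-a}p\Bigr)+\tau(pm).
\]
This proves~\eqref{eq:claim}. Since $\eta_p\le2K/\ln p$, we have
$\tau(m)\le12K\sigma(n)/\varepsilon=3K\sqrt{\sigma(n)}$. Thus
\begin{equation}\label{eq:sqfree}
             E(C)/m\le\bigl(R(C)-\kappa\bigr)_++(3K+3)\sqrt{\sigma(n)} .
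\end{equation}

\emph{Repeated prime factors.}
Let $m$ be the product of the distinct prime divisors of $n$, and put $t=n/m$. Let $C$ be the code of
length $m$ with spectrum $S_0=\{d\mid m:dt\in S\}$. The words $\sum_{i<t}X^ic_i(X^t)$ with $c_i\in C$ form
a cyclic code $\widetilde D$ of length $n$. It interleaves $t$ copies of $C$, so it has the same rate
and the same equivocation per symbol as $C$. The $t$th power of a root of unity of order $d$ has order
$d/\gcd(d,t)$. Hence $\widetilde D$ has spectrum $\{d\mid n:d/\gcd(d,t)\in S_0\}$, which agrees with $S$ on
the multiples of $t$. Any other divisor of $n$ divides $n/p^2$ for some prime $p$ with $p^2\mid n$.
The orders on which the two spectra differ thus have total dimension at most
$n\sum_{p\mid n}p^{-2}\le n\sqrt{\sigma(n)}$. Applying~\eqref{eq:mono} to the inclusions of $D_S$ and
$\widetilde D$ in their sum, we obtain
\[
 \frac{E(D_S)}n-\bigl(R(D_S)-\kappa\bigr)_+
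 \le\frac{E(\widetilde D)}n-\bigl(R(\widetilde D)-\kappa\bigr)_++\sqrt{\sigma(n)} .
\]
The theorem now follows from~\eqref{eq:sqfree}.
\end{proof}

\subsection{The symbol error probability}
Let $P_{\rm s}(C)$ be the error probability of the maximum a posteriori estimate of one symbol of a
uniform codeword. For a cyclic code it does not depend on the position.

\begin{corollary}\label{main:symbol}
For each symmetric channel of capacity $\kappa>0$ there is a constant $K_1$ such that every cyclotomic
code of length $n$ and rate $R<\kappa$ satisfies
\[
                     P_{\rm s}(D_S)\le\frac{K_1\sqrt{\sigma(n)}}{\kappa-R}.
\]
For a sequence of lengths greater than one, the following conditions are equivalent.
\begin{enumerate}
\item The least prime factor tends to infinity.
\item $P_{\rm s}(D_S)\to0$ for every choice of spectra and every symmetric channel with
$\kappa>\limsup R(D_S)$.
\end{enumerate}
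\end{corollary}

\begin{proof}
Let $X$ be uniform on $D_S$, let $Y$ be the output, and let $Y_{\sim i}$ omit position $i$. The number
$I_0=I(X_i;Y_i\mid Y_{\sim i})$ does not depend on $i$. Erase each output independently with probability
$t=1-R/\kappa$, and let $A$ be the set of retained positions. The resulting channel is symmetric and has
capacity $R$. By Theorem~\ref{main}, the mean of $H(X\mid Y_A)$ is at most $K_0n\sqrt{\sigma(n)}$.
For $i\notin B$ we have $I(X;Y_i\mid Y_B)=H(Y_i\mid Y_B)-H(Y_i\mid X_i)\ge I_0$. Revealing the erased outputs
one at a time gives $H(X\mid Y_A)\ge(n-|A|)I_0$. Hence $I_0\le K_0\sqrt{\sigma(n)}/t$, and $t\ge\kappa-R$.

Let $W_x$ be the output law for input $x$, and put $v=\min_{x\ne x'}\|W_x-W_{x'}\|_1$. The shifts of the
noise that preserve the law of $(Z,\Theta)$ form an $\F$-subspace of $\F$. It is zero because
$\kappa>0$, so $v>0$. Let $\pi$ be the posterior law of $X_i$ given $Y_{\sim i}$, and put
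$\overline W=\sum_x\pi(x)W_x$. Pinsker's inequality and the triangle inequality give
\[
 \begin{aligned}
 I_0\ln q&\ge\tfrac12\,\mathbb E\sum_x\pi(x)\|W_x-\overline W\|_1^2
   \ge\tfrac18\,\mathbb E\sum_{x,x'}\pi(x)\pi(x')\|W_x-W_{x'}\|_1^2\\
  &\ge\tfrac18v^2\,\mathbb E\bigl(1-\max_x\pi(x)\bigr)\ge\tfrac18v^2P_{\rm s}(D_S).
 \end{aligned}
\]
This proves the bound, and shows that condition~1 implies condition~2.

Conversely, suppose that a prime $p$ divides infinitely many of the lengths. At those lengths take the
cyclotomic code generated by $X^{n/p}-1$, and at the others take the zero code. The former interleaves
$n/p$ zero-sum codes of length $p$. On an erasure channel with erasure probability in $(0,1/p)$, its rate
is below capacity and its symbol error probability is a positive constant.
\end{proof}

\section{Block decoding in quasi-linear time}\label{sec:dec}

We now specify the lengths. Fix $R\in(0,1)$ and let $\pi_i$ denote the $i$th prime. For a large integer
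$P$ put $T=\lceil\ln\ln P\rceil$. Let $m$ be the product of the primes $\pi_i\in(P,P^{1/R}]$ whose index $i$
is not a square. Define
\begin{equation}\label{eq:lengths}
 j=2^{m^2},\qquad r_i=\pi_{(T+i)^2}\quad(1\le i\le2j),\qquad r=r_1\cdots r_{2j},\qquad n=mr .
\end{equation}
The length $n$ is squarefree, and it is coprime to any given $q$ for all large $P$. The primes dividing
$m$ set the rate. The primes $r_i$ begin at a much smaller size, but are too sparse to affect the
limiting rate. Limits in this section are taken as $P\to\infty$.

\begin{theorem}\label{dec:main}
At the lengths~\eqref{eq:lengths}, the code $V_n^{(n)}$ has rate tending to $R$. For every finite field
and every symmetric channel of capacity greater than $R$, it has a decoder using $O(n\ln n)$ arithmetic
operations whose block error probability is at most
\[
                         \exp(-2^j)=\exp\bigl(-d^{\,1/2-o(1)}\bigr)
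\]
for all large $P$. Here $d$ is the minimum distance of the code.
\end{theorem}

\begin{proof}
We have $\sum_i1/r_i\le1/T$, and the primes of square index exceeding $P$ have reciprocal sum tending to
zero. Mertens' theorem~\cite[Sec.~2.2]{mv} therefore shows that both $\varphi(m)/m$ and $\varphi(n)/n$ tend
to $R$. Chebyshev's estimate gives $r_i\le(T+i)^3$ for large $P$. Thus $\ln n=O(j\ln j)$. The number of
prime factors of $n$ is $(2+o(1))j$, so $2^j=d^{1/2-o(1)}$.

\emph{The initial estimates.}
Each of the $r$ slices of length $m$ of a codeword lies in $V_m^{(m)}$. In each received slice, compute
the maximum a posteriori estimate of every noise symbol from the coset and the side information, and
subtract it. The error in this estimate depends only on the noise and side information in that slice.
By Corollary~\ref{main:symbol} its probability is at most $\epsilon_0=O((\ln P)^{-1/2})$. Summing over the
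coset takes $O(mq^m)$ operations per slice. Since $q^m\le j\le\ln n$ for large $P$, the total is
$O(n\ln n)$.

\emph{Squaring the error.}
Call a coset of the subgroup of order $mr_1\cdots r_{2i}$ an \emph{$i$-block}. Suppose that after $i$ rounds
every symbol has an estimate with error probability at most $\epsilon_i$, the error depending only on
the noise and side information in its $i$-block. For each position form three candidates. The first is
its current estimate. The other two are the negatives of the sums of the remaining estimates on its lines
in directions $r_{2i+1}$ and $r_{2i+2}$. Take a value shared by two candidates if there is one, and
otherwise keep the first.

A codeword sums to zero on every line, so each candidate is wrong with probability at most
$r_{2i+2}\epsilon_i$. The three errors depend on disjoint collections of $i$-blocks and are therefore
independent. The new estimate can be wrong only if two candidates are wrong. Its error depends only on
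the $(i+1)$-block, and we may take
\[
                        \epsilon_{i+1}=3r_{2i+2}^2\,\epsilon_i^2 .
\]
It follows that
\[
 \ln\epsilon_j=2^j\Bigl(\ln\epsilon_0+\sum_{i<j}2^{-i-1}\ln(3r_{2i+2}^2)\Bigr)
      \le2^j\bigl(\ln\epsilon_0+O(\ln T)\bigr)\le-2^{j+1}
\]
for large $P$. Since $\ln n\le2^j$, the probability that any symbol is wrong after $j$ rounds is at most
$n\epsilon_j\le\exp(-2^j)$. By computing each line sum once, a round takes $O(n)$ operations, and
there are $j\le\ln n$ rounds.
\end{proof}

The minimum distance of $V_n^{(n)}$ limits its error probability. If multiplier invariance is not
required, one further factor brings the exponent close to the length.

\begin{corollary}\label{dec:bch}
For every prime power $q$ and $R\in(0,1)$ there are explicit cyclic codes over $\F$, of lengths
$N\to\infty$ and rates tending to $R$, with the following property. On every symmetric channel of
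capacity greater than $R$ they can be decoded in $N(\ln N)^{O(1)}$ operations with block error probability
at most $\exp\bigl(-N/(\ln N)^{1+o(1)}\bigr)$.
\end{corollary}

\begin{proof}
Take $n$ and $j$ as in~\eqref{eq:lengths}. Let $a$ be the least prime with $a^2\ge\exp(2^j)$. By Bertrand's
postulate $\exp(-2^j)\le4/a^2$, and $n=a^{o(1)}$. Put $n'=(q^a-1)/(q-1)$. For $a>q$, every prime factor of
$n'$ is congruent to one modulo $a$, so $n'$ is coprime to $n$ for large $P$. Let $B$ be the narrow-sense
BCH code of length $n'$ and designed distance $2t+1$, where $t=\lfloor n'/(an)\rfloor$. Its redundancy is at
most $2ta\le2n'/n$. The product $V_n^{(n)}\otimes B$ is a cyclic code~\cite{bw} of length $N=nn'$ and rate
tending to $R$.

Decode the $n'$ slices of length $n$ by Theorem~\ref{dec:main}. Then correct up to $t$ errors in each of
the $n$ words of $B$, which takes $n'(\ln n')^{O(1)}$ operations per word~\cite{jus}. This succeeds unless
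more than $t$ slices were decoded incorrectly. The slices fail independently, so that event has
probability at most
\[
       \binom{n'}{t+1}\Bigl(\frac4{a^2}\Bigr)^{t+1}\le\Bigl(\frac{4en}{a}\Bigr)^{t+1}\le e^{-t-1}.
\]
Finally $t+1\ge N/(an^2)$ and $\ln N\sim a\ln q$.
\end{proof}

\section{Extensions attaining the sphere-covering bound}\label{sec:cov}

The covering radius $\rho(C)$ is the greatest Hamming distance of a word from $C$. Let $H_q$ be the
$q$-ary entropy function on $[0,1-1/q]$. For a code of length $n$ and rate $R$, the sphere-covering bound
gives $\rho(C)\ge nH_q^{-1}(1-R)$, and general linear codes attain this asymptotically~\cite[Ch.~12]{chll}.
Theorem~\ref{main} controls the distance of a typical word from a cyclotomic code. To control every word,
it suffices that the code contain all words of a suitable period.

\begin{theorem}\label{cov:main}
Let $n=mr$ with $\gcd(m,r)=1$ and $r>1$, and suppose $\Div(m)\subseteq S\subseteq\Div(n)$. Put
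$\xi=1-\varphi(r)/r$ and $\delta=H_q^{-1}(1-R(D_S))$. Then
\[
 \delta\le\frac{\rho(D_S)}n\le\delta+\xi+
        \Bigl(\tfrac12\bigl(\xi+K_0\sqrt{\sigma(m)}\bigr)\ln q\Bigr)^{1/2}.
\]
\end{theorem}

\begin{proof}
Write $R=R(D_S)$, and let $C$ be the code of length $m$ with spectrum $\{d\mid m:dr\in S\}$. Then
\[
              D_S\supseteq C\otimes V_r^{(r)}+\F^m\otimes V_1^{(r)} .
\]
The orders not divisible by $r$ have total dimension $\xi n$, so $R\le R(C)+\xi$.

Send a uniform word of $C$ over the $q$-ary symmetric channel with error probability $\delta$, which has
capacity $R$. The received word $Y$ has entropy $mR(C)+m(1-R)-E(C)$. By Theorem~\ref{main},
\[
       m-H(Y)\le m\bigl((R-R(C))_++K_0\sqrt{\sigma(m)}\bigr)\le m\bigl(\xi+K_0\sqrt{\sigma(m)}\bigr).
\]
Marton's transportation inequality~\cite{marton} states that a random word $Y\in\F^m$ can be coupled with
a uniform word so that their mean Hamming distance is at most $(\tfrac12m(m-H(Y))\ln q)^{1/2}$. Since $Y$
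has mean distance at most $\delta m$ from $C$, a uniform word has mean distance at most
$(\delta+\zeta)m$ from $C$. Here $\zeta$ denotes the square root in the statement.

Now let $w\in\F^n$ be arbitrary, with slices $w_i\in\F^m$, $i\in\mathbb Z/r\mathbb Z$. Fix an information
set $I$ of $V_r^{(r)}$, so that $|I|=\varphi(r)$. Choose $u\in\F^m$ uniformly. For each $i\in I$, let
$c_i\in C$ be nearest to $w_i-u$. These slices extend to a word of $C\otimes V_r^{(r)}$. Adding $u$ to each
of its slices gives a word of $D_S$. Every $w_i-u$ is uniform, so the mean distance of this codeword from
$w$ is at most
\[
           \varphi(r)(\delta+\zeta)m+(r-\varphi(r))m\le(\delta+\zeta+\xi)n .
\]
Some choice of $u$ attains this bound.
\end{proof}

\begin{corollary}\label{cov:ext}
Let $n=mr$ be as in~\eqref{eq:lengths}, let $k$ be its number of prime factors, and put
$S=\{n\}\cup\Div(m)$. Over every finite field and for all large $P$, the supercode $D_S$ of $V_n^{(n)}$
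has minimum distance $2^k$. Its rate tends to $R$, and $\rho(D_S)/n\to H_q^{-1}(1-R)$.
\end{corollary}

\begin{proof}
The extension adds $m=n/r$ dimensions. Since $\xi\le1/T$ and $\sigma(m)\to0$, the assertions about the rate
and the covering radius follow from Theorems~\ref{dec:main} and~\ref{cov:main}. For the distance we use
line sums, as in the treatment of the constant component in~\cite[Sec.~II]{zw}. A word of $D_S$ outside
$V_n^{(n)}$ is obtained from a word of $V_n^{(n)}$ by adding a nonzero $u\in\F^m$ to each slice. Choose a
position $y$ with $u_y\ne0$. Each of the $r/r_1$ lines in direction $r_1$ lying over $y$ has sum
$r_1u_y\ne0$. The weight is therefore at least $r/r_1\ge4^{2j-1}\ge2^k$, since $k\le3j$. The subcode
$V_n^{(n)}$ has minimum distance exactly $2^k$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{zw} L.~Zhu and H.~Wu, ``Optimal cyclotomic spectra for distance-preserving extensions of cyclic
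codes,'' arXiv:2611.39829, 2026.
\bibitem{elias} P.~Elias, ``Error-free coding,'' \emph{Trans. IRE Prof. Group Inf. Theory}, vol.~4,
pp.~29--37, 1954.
\bibitem{ctb} G.~Caire, G.~Taricco, and G.~Battail, ``Weight distribution and performance of the iterated
product of single-parity-check codes,'' in \emph{Proc. IEEE GLOBECOM}, 1994.
\bibitem{cos} M.~C. Co\c{s}kun, G.~Liva, A.~Graell~i~Amat, M.~Lentmaier, and H.~D. Pfister, ``Successive
cancellation decoding of single parity-check product codes: Analysis and improved decoding,''
\emph{IEEE Trans. Inf. Theory}, vol.~69, 2023.
\bibitem{kud} S.~Kudekar, S.~Kumar, M.~Mondelli, H.~D. Pfister, E.~\c{S}a\c{s}o\u{g}lu, and R.~Urbanke,
``Reed--Muller codes achieve capacity on erasure channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~63,
pp.~4298--4316, 2017.
\bibitem{kcp} S.~Kumar, R.~Calderbank, and H.~D. Pfister, ``Beyond double transitivity: Capacity-achieving
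cyclic codes on erasure channels,'' in \emph{Proc. IEEE Inf. Theory Workshop}, 2016.
\bibitem{nk} L.~P. Natarajan and P.~Krishnan, ``Berman codes: A generalization of Reed--Muller codes that
achieve BEC capacity,'' arXiv:2202.09981, 2022.
\bibitem{rp} G.~Reeves and H.~D. Pfister, ``Reed--Muller codes on BMS channels achieve vanishing bit-error
probability for all rates below capacity,'' \emph{IEEE Trans. Inf. Theory}, vol.~70, pp.~920--949, 2024.
\bibitem{as} E.~Abbe and C.~Sandon, ``A proof that Reed--Muller codes achieve Shannon capacity on
symmetric channels,'' in \emph{Proc. 64th IEEE Symp. Found. Comput. Sci.}, 2023.
\bibitem{cpolar} N.~Rengaswamy and H.~D. Pfister, ``Cyclic polar codes,'' in \emph{Proc. IEEE Int. Symp.
Inf. Theory}, 2015.
\bibitem{ggmt1} W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, ``On a conjecture of Marton,''
\emph{Ann. of Math.}, vol.~201, pp.~515--549, 2025.
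\bibitem{ggmt2} W.~T. Gowers, B.~Green, F.~Manners, and T.~Tao, ``Marton's conjecture in abelian groups with
bounded torsion,'' arXiv:2404.02244, 2024.
\bibitem{assv} E.~Abbe, C.~Sandon, V.~Shashkov, and M.~Viazovska, ``Polynomial Freiman--Ruzsa, Reed--Muller
codes and Shannon capacity,'' arXiv:2411.13493, 2024.
\bibitem{arikan} E.~Ar\i kan, ``Channel polarization: A method for constructing capacity-achieving codes for
symmetric binary-input memoryless channels,'' \emph{IEEE Trans. Inf. Theory}, vol.~55, pp.~3051--3073, 2009.
\bibitem{forney} G.~D. Forney, Jr., \emph{Concatenated Codes}. MIT Press, 1966.
\bibitem{pr} H.~D. Pfister and G.~Reeves, ``From symmetry to capacity: Nested codes on binary memoryless
symmetric channels,'' arXiv:2504.15394, 2025.
\bibitem{zhang} B.~Zhang, ``From bit to block: Capacity achievement via code concatenation,''
arXiv:2607.05816, 2026.
\bibitem{mv} H.~L. Montgomery and R.~C. Vaughan, \emph{Multiplicative Number Theory I: Classical Theory}.
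Cambridge Univ. Press, 2007.
\bibitem{bw} H.~O. Burton and E.~J. Weldon, Jr., ``Cyclic product codes,'' \emph{IEEE Trans. Inf. Theory},
vol.~11, pp.~433--439, 1965.
\bibitem{jus} J.~Justesen, ``On the complexity of decoding Reed--Solomon codes,'' \emph{IEEE Trans. Inf.
Theory}, vol.~22, pp.~237--238, 1976.
\bibitem{chll} G.~Cohen, I.~Honkala, S.~Litsyn, and A.~Lobstein, \emph{Covering Codes}. North-Holland, 1997.
\bibitem{marton} K.~Marton, ``Bounding $\bar d$-distance by informational divergence: A method to prove
measure concentration,'' \emph{Ann. Probab.}, vol.~24, pp.~857--866, 1996.
\end{thebibliography}
\end{document}
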